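\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{eg}[df]{Example}
\newtheorem{rem}[df]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{co}[df]{Corollary}
\newtheorem{lm}[df]{Lemma}
\newtheorem{Mthm}{Theorem}
\renewcommand{\theMthm}{\Alph{Mthm}}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Ks}{\mathcal K}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Fer}{\mathrm{Fer}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vt}{\mathbin{\overline\otimes}}
\newcommand{\wt}{\widetilde}

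\title{Permutation Coverings and Defects of Conformal Nets:\\
The Free Fermions Are Not Periodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Let $\Fer(n)$ be the conformal net of $n$ chiral free fermions. Motivated by
the periodicity of topological modular forms, Douglas and Henriques
conjectured that $\Fer(n)$ and $\Fer(n+576)$ are joined by an invertible
defect. We disprove this conjecture, and show that no other period is possible.

This is a consequence of a theorem on arbitrary strongly additive conformal
nets, rational or not: if the chiral central charge is nonzero, then no
subalgebra of an interval algebra admitting a faithful normal conditional
expectation can separate the two ends of the interval. The proof realizes
permutation-twisted representations as untwisted ones on coverings of the
circle, and compares coverings of three different degrees.

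We deduce that nets joined by an interface of finite index have the same
central charge, with no assumption of covariance or positive energy at the
interface. We also deduce that a strongly additive chiral net admits no
locality-preserving isomorphism to a spin chain, even one with
infinite-dimensional sites.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations from topological modular forms}

\subsubsection*{The periodicity conjecture}

Conformal nets are the objects of a $3$-category whose $1$-morphisms are
defects and whose $2$-morphisms are sectors \cite{BDH15,BDH18,BDH19}. A basic
problem is to decide when two nets are \textbf{Morita equivalent}, that is,
joined by an invertible defect.

The best known instance concerns the $\Zbb/2$-graded net $\Fer(n)$ of $n$ real
chiral free fermions, whose central charge is $n/2$. Douglas and Henriques
\cite{DH11} proposed that these nets play the role for the cohomology theory
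$\mathit{TMF}$ that Clifford algebras play for real $K$-theory. Real
$K$-theory has period $8$, and so do the Clifford algebras up to Morita
equivalence. Since $\mathit{TMF}$ has period $576$, they conjectured that
\emph{$\Fer(n)$ and $\Fer(n+576)$ are Morita equivalent for every $n$}. They
proved that no period is smaller than $24$.

\subsubsection*{Why the topological obstructions do not suffice}

A defect is a family of von Neumann algebras. It is not required to carry a
Hamiltonian, or to be compatible with the stress tensors at the defect point.
Thus the central charge $c$ is not visibly a Morita invariant. The invariants
suggested by topological field theory detect only its residues: the Witt class
of the representation category is sensitive to $c$ modulo $8$ \cite{DMNO13},
and the anomalies of permutation orbifolds of holomorphic nets to $c$ modulo
$24$ \cite{EG18,Bis20}. These residues vanish for $\Fer(576)$.

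The goal of this article is to find an obstruction that detects the real number
$c$ itself.

\subsection{Main result: the central charge obstructs cuts}

\subsubsection*{Cuts}

We work with \textbf{nets with anomaly $c$} (Def.~\ref{df:net}). Every
strongly additive conformal net with central charge $c$ is an example. So is
the product of a left-moving and a right-moving such net, with
$c=c_L-c_R$. A \textbf{collar} of an interval $I$ is a subinterval containing
exactly one endpoint of $I$.

\begin{df}\label{df:cut}
A \textbf{cut} of a net $\A$ is a unital von Neumann subalgebra $M$ of some
$\A(I)$ such that:
\begin{enumerate}[label=(\arabic*)]
\item there is a faithful normal conditional expectation $\A(I)\to M$;
\item for some collars $I_-,I_+$ at opposite ends of $I$, the algebra $M$
contains $\A(I_-)$ and commutes with $\A(I_+)$.
\end{enumerate}
\end{df}

For instance, a factorization $\A(I)=M_-\vt M_+$ with
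$\A(I_\pm)\subset M_\pm$ gives a cut. The split property provides many
algebras satisfying (2), so the force of the definition lies in (1).

\begin{Mthm}[Cf.\ Thm.~\ref{thm:main}]\label{A}
A net with anomaly $c\neq0$ has no cut.
\end{Mthm}

\subsubsection*{Defects}

After folding, a defect with suitable finiteness properties produces a cut. We
call the data needed for this a \textbf{finite interface}
(Def.~\ref{df:interface}). It need not be invertible.

\begin{Mthm}\label{B}
\leavevmode
\begin{enumerate}
\item (Thm.~\ref{thm:interface}) Two nets joined by a finite interface have the
same anomaly.
\item (Thm.~\ref{thm:fermion}) For every $n\geq1$, there is no invertible
defect between $\Fer(n)$ and the trivial net $\Fer(0)$. In particular, the
periodicity conjecture of \cite{DH11} is false.
\end{enumerate}
\end{Mthm}

The same argument shows that no nontrivial holomorphic conformal net is Morita
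equivalent to the trivial net. This includes those with $c\in24\Zbb$, such as
the moonshine net.

\subsubsection*{Permutation coverings}

Our starting point is the principle developed by Gui \cite{Gui21}: the
permutation-twisted theory of a tensor power is the untwisted theory on a
covering, and inserting $x^{\otimes N}$ downstairs amounts to inserting $x$ on
every sheet. We need it only for cyclic coverings of the circle, where the
twisted representations go back to \cite{BDM02,LX04}. The argument has three
parts.

First, a cut yields two local Jones projections $e_0,e_1$. On a covering of odd
degree $N\geq3$, their $2N$ lifts commute, and their product has rank one.
Moreover, a local change of the covering changes this line by a local operator.

Second, the twisted rotation by $2\pi$ preserves the line. A priori, its
eigenvalue is known only up to an $N$-th root of unity, and this ambiguity
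would hide any $c\in24\Zbb$. We remove it by showing that the line meets a
natural positive cone, so that it is not orthogonal to the twisted vacuum. The
eigenvalue is therefore $e^{-2\pi ic/(24N)}$, up to a factor that is local in
the covering map.

Third, we insert two extra sheets at one point, at a distant point, or at both.
The two insertions do not interact. Hence the second difference
\[
\frac c{24}\Big(\frac1N-\frac2{N+2}+\frac1{N+4}\Big)
\]
is an integer. For large $N$ this forces $c=0$.

\subsection{Motivations from lattice systems}

It is widely expected that a chiral conformal field theory cannot be realized
on a one-dimensional lattice whose Hilbert space is a tensor product.
Hellerman, Orlando and Watanabe \cite{HOW21} gave a physical argument that the
gravitational anomaly obstructs both boundaries and local tensor
factorizations. Theorem~\ref{A} yields a rigorous statement of this kind.

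\begin{Mthm}[Cf.\ Thm.~\ref{thm:spread}]\label{Cthm}
Let $\A$ be a net with anomaly $c$, restricted to the real line.
\begin{enumerate}
\item If $\A$ is isomorphic with bounded spread to a spin chain, then $c=0$.
\item If $\A$ is isomorphic with bounded spread to a completely rational
conformal net $\B$, then $c$ is the central charge of $\B$.
\end{enumerate}
\end{Mthm}

The isomorphisms are not assumed to respect translations, a Hamiltonian, or a
state.

The earlier work closest to our method is due to Sopenko and concerns
invertible states of \emph{two}-dimensional lattice systems. In \cite{Sop24},
permutation defects are used to define an index that detects the Chern number
of free fermions modulo $48$. In \cite{Sop25}, reflection positivity is used to
fix a $\Zbb/N$ rotation charge and so to refine the index, conjecturally to the
full chiral central charge. The idea of fixing the root of unity by positivity
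is taken from there. That the central charge appears as a $1/N$ correction to
the phase of a translation is the momentum polarization of \cite{TZQ13}. We use
no results from these papers. What we add is the construction of commuting
local projections from a conditional expectation, which requires neither
invertibility nor rationality, and the exact comparison of different degrees.

\subsection{Future directions}

We do not prove a converse. Boundary theories with equal left and right chiral
halves are constructed in \cite{LR04,Gui26}, but we do not know whether any two
holomorphic nets with the same central charge are Morita equivalent. It would
also be desirable to remove complete rationality from
Theorem~\ref{Cthm}(2), and strong additivity from Theorem~\ref{A}.

\subsection{Outline}

Chapter 1 fixes the setting and computes the twisted rotation on a covering.
In Chapter 2, we lift a cut to a covering and compare the resulting line with
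the twisted vacuum. Chapter 3 proves Theorem~\ref{A}. Chapter 4 derives
Theorems~\ref{B} and~\ref{Cthm}.

\section{General results}

\subsection{The setting}

All Hilbert spaces are separable, and all von Neumann algebras and
representations are unital. Let $S^1=\Rbb/2\pi\Zbb$. An \textbf{interval} is a
closed arc $I=[a,b]$ other than a point or the whole circle, and $I'$ is the
closure of its complement. Let $r(\theta)=-\theta$. We identify a vector field
$f\partial_\theta$ with the function $f$. For a diffeomorphism $\gamma$, define
$\gamma_*f$ and the Schwarzian $S\gamma$ by
\[
(\gamma_*f)\circ\gamma=\gamma'f,\qquad
S\gamma=(\gamma''/\gamma')'-\tfrac12(\gamma''/\gamma')^2 .
\]

\begin{df}\label{df:net}
A \textbf{net with anomaly $c\in\Rbb$} is an inclusion-preserving family of von
Neumann algebras $\A(I)$ on a Hilbert space $\Hs$, with a unit vector $\Omega$,
satisfying the following conditions.
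\begin{enumerate}[label=(N\arabic*)]
\item Each $\A(I)$ is a type III factor, generated by the algebras of the
intervals in the interior of $I$. Moreover $\A(I')=\A(I)'$.

\item If $I_1\cup I_2$ is an interval, then
$\A(I_1)\vee\A(I_2)=\A(I_1\cup I_2)$. If $I_1\cap I_2=\emptyset$, then
multiplication extends to an isomorphism
$\A(I_1)\vt\A(I_2)\to\A(I_1)\vee\A(I_2)$.

\item The group of all diffeomorphisms of $S^1$ has a projective representation
$U$ on $\Hs$, where $U(\gamma)$ is unitary or antiunitary according to the
orientation of $\gamma$. The map $\gamma_*=\Ad U(\gamma)$ sends $\A(I)$ onto
$\A(\gamma I)$, and is the identity on $\A(I)$ if $\gamma$ is the identity on
$I$. The vector $\Omega$ is cyclic and separating for $\A([0,\pi])$, and its
modular conjugation $J$ represents $U(r)$.

\item Each real smooth vector field $f$ has a self-adjoint operator $T(f)$ such
that $e^{itT(f)}$ represents $U(\exp tf)$. These operators have a common core
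on which $T$ is linear. We have $T(1)\Omega=-\frac c{24}\Omega$, and for
orientation-preserving $\gamma$,
\begin{equation}\label{eq:schwarz}
U(\gamma)T(f)U(\gamma)^{-1}
=T(\gamma_*f)-\frac c{24\pi}\int_{S^1}f\,S\gamma\,d\theta .
\end{equation}
\end{enumerate}
\end{df}

\begin{eg}\label{eg:nets}
A nontrivial, strongly additive, diffeomorphism covariant conformal net with
central charge $c$ is a net with anomaly $c$. Condition (N1) and the geometric
action of $J$ are in \cite{BGL93,GF93}, and the split property is in
\cite{MTW18}. The projective identity $JU(\gamma)J=U(r\gamma r)$ follows from
the uniqueness of the diffeomorphism symmetry \cite{CW05}. In (N4), $T$ is the
stress tensor in the angular coordinate, so that $T(1)=L_0-c/24$; see
\cite{CW05,FH05}. Strong additivity is among the axioms of \cite{BDH15}, and is
part of complete rationality \cite{KLM01}.

If $\B$ has anomaly $c$, then its \textbf{mirror net}
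\[
\overline\B(I)=\B(rI),\qquad \overline U(\gamma)=U(r\gamma r),\qquad
\overline T(f)=T(r_*f)
\]
has anomaly $-c$. Anomalies add under tensor products.
\end{eg}

Fix a net $\A$ with anomaly $c$. If $I_1,I_2$ meet in one point and
$I=I_1\cup I_2$, then (N1) and (N2) give
\begin{equation}\label{eq:rel}
\A(I_1)'\cap\A(I)=\A(I_2).
\end{equation}
By (N1) and (N3), $U(\gamma)\in\A(I)$ if $\gamma$ is supported in $I$. By (N3),
the restriction of $\gamma_*$ to $\A(I)$ depends only on $\gamma|_I$. Thus
every diffeomorphism $\iota:I_1\to I_2$ induces a map
$\iota_*:\A(I_1)\to\A(I_2)$, compatibly with composition and restriction.

\subsection{Coverings and permutation-twisted representations}

A \textbf{covering} is a smooth map $\varphi:S^1\to S^1$ with $\varphi'>0$. Let
$N$ be its degree. Over an interval $I$, it has $N$ local inverses $\iota$. We
call the elements $\iota_*(x)$ the \textbf{lifts} of $x\in\A(I)$. Sending
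$x_1\otimes\cdots\otimes x_N$ to the product of the lifts of $x_1,\dots,x_N$ to
consecutive sheets makes $\Hs$ into the cyclically twisted representation of
$\A^{\otimes N}$ constructed in \cite{LX04}. Rotation of the base by $2\pi$ acts
on this representation by
\[
W_\varphi=e^{2\pi iT(f_\varphi)},\qquad f_\varphi=1/\varphi' .
\]
Note that $\exp(2\pi f_\varphi)$ is a deck transformation of $\varphi$.

Choose a diffeomorphism $\gamma$ with $\varphi(\gamma(\theta))=N\theta$. We
call $\Omega_\varphi=U(\gamma)\Omega$ the \textbf{twisted vacuum}.

\begin{lm}\label{lm:spin}
We have $W_\varphi\Omega_\varphi=\vartheta_\varphi\Omega_\varphi$, where
\begin{equation}\label{eq:spin}
\boxed{~\vartheta_\varphi=\exp\Big(-\frac{2\pi ic}{24N}
-\frac{ic}{24}\int_{S^1}\frac{(f_\varphi')^2}{f_\varphi}\,d\theta\Big)~}
\end{equation}
\end{lm}

\begin{proof}
We have $\gamma_*1=Nf_\varphi$. A change of variables gives
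\[
\int S\gamma=-\frac12\int(\gamma''/\gamma')^2
=-\frac N2\int\frac{(f_\varphi')^2}{f_\varphi}.
\]
By \eqref{eq:schwarz} with $f=1$, the vector $\Omega_\varphi$ is an eigenvector
of $T(f_\varphi)$ with eigenvalue
$-\frac c{24N}-\frac c{48\pi}\int(f_\varphi')^2/f_\varphi$.
\end{proof}

\subsection{Standard forms}

Set $Q=\A([0,\pi])$. Its \textbf{natural cone} $\mathcal P$ is the closure of
$\{xJx\Omega:x\in Q\}$. We use the following standard facts
\cite{Haa75,Tak}.

\begin{enumerate}[label=(S\arabic*)]
\item The conjugation $J$ fixes $\mathcal P$ pointwise. Every normal positive
functional on $Q$ is represented by a unique vector in $\mathcal P$. For a
faithful functional, this vector is cyclic and separating, with the same
modular conjugation and natural cone as $\Omega$. No nonzero vector of
$\mathcal P$ is orthogonal to $\Omega$. Every automorphism of $Q$ is
implemented by a unitary commuting with $J$ and preserving $\mathcal P$.

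\item (Takesaki's theorem) Let $\omega$ be a faithful normal state on $Q$,
represented by $\eta\in\mathcal P$. A von Neumann subalgebra $M$ is invariant
under the modular group $\sigma^\omega$ if and only if there is an
$\omega$-preserving normal conditional expectation $E:Q\to M$. In that case the
\textbf{Jones projection} $e$ onto $\overline{M\eta}$ commutes with $M$ and
$J$, and $exe=E(x)e$ for $x\in Q$. The modular data of $(M,\eta)$ on $e\Hs$ are
the restrictions of those of $(Q,\eta)$.

\item If $\xi,\xi'$ induce the same functional on a von Neumann algebra $M$,
then there is a partial isometry $v\in M'$ with $v\xi=\xi'$ and $v^*v\xi=\xi$.

\item In a type III factor on a separable Hilbert space, every nonzero
projection is equivalent to $1$. Any two nonzero normal representations of such
a factor on separable Hilbert spaces are unitarily equivalent.
\end{enumerate}

For $\zeta\in\Hs$, let $|\zeta|\in\mathcal P$ be the vector inducing the same
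functional on $Q$ as $\zeta$.

\begin{lm}\label{lm:cone}
Let $\gamma$ be an orientation-preserving diffeomorphism that fixes $0$ and
$\pi$ and commutes with $r$. Then $U(\gamma)$ is represented by a unitary $V$
such that $|V\zeta|=V|\zeta|$ for all $\zeta\in\Hs$.
\end{lm}

\begin{proof}
Let $V$ implement $\gamma_*|_Q$ as in (S1). Then $|V\zeta|=V|\zeta|$ by
uniqueness. For $x\in Q$ we have
$VJxJV^*=r_*\gamma_*(x)=\gamma_*(JxJ)$. Hence $\Ad V=\gamma_*$ on
$Q\vee Q'=B(\Hs)$.
\end{proof}

\section{Relating cuts and permutation-twisted vacua}

Throughout this chapter, $\A$ is a net that has a cut.

\subsection{From a cut to local Jones projections}

\begin{lm}\label{lm:normalize}
There are $\epsilon\in(0,\pi/2)$, a faithful normal state $\omega$ on $Q$, and
$\sigma^\omega$-invariant subfactors $M_0^+,M_1^-\subset Q$, each the relative
commutant of the other, such that
\[
\A([0,\epsilon])\subset M_0^+,\qquad \A([\pi-\epsilon,\pi])\subset M_1^- .
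\]
\end{lm}

\begin{proof}
By (N3), we may assume that the cut $M$ lies in $Q$, contains
$\A([0,\epsilon])$, and commutes with $\A([\pi-\epsilon,\pi])$. Choose a
faithful normal state $\omega$ preserved by the expectation, and let
$\eta\in\mathcal P$ represent it. Put
\[
M_1^-=M'\cap Q,\qquad M_0^+=(M_1^-)'\cap Q .
\]
By (S2), these algebras have all the required properties, except that their
common center $Z=M_0^+\cap M_1^-$ may be nontrivial. By \eqref{eq:rel}, we have
$Z\subset\A(K)$ for $K=[\epsilon,\pi-\epsilon]$. By (S2), $\sigma^\omega$ fixes
$Z$ pointwise. Hence $JpJ\eta=p\eta$ for every projection $p\in Z$.

Suppose that $Z$ has no minimal projection. Choose successively finer finite
partitions of unity $(p_{n,i})_i$ in $Z$ with $\max_i\omega(p_{n,i})\to0$. The
projections $q_n=\sum_ip_{n,i}Jp_{n,i}J$ decrease and fix $\eta$. By (N2), the
product of $\omega$ and its mirror image is a faithful normal state on
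$\A(K)\vee\A(rK)$. Its value on $q_n$ is $\sum_i\omega(p_{n,i})^2$, which tends
to $0$. Thus $q_n\to0$ strongly, a contradiction.

So $Z$ has a minimal projection $p$. The algebras $pM_0^+$ and $pM_1^-$ are
factors, and each is the relative commutant of the other in $pQp$. They are
invariant under the modular group of $\omega|_{pQp}$, since $\sigma^\omega$
fixes $p$. By (S4), there is an isometry $v\in\A(K)$ with $vv^*=p$. The
isomorphism $pQp\to Q$, $y\mapsto v^*yv$, sends $px$ to $x$ for $x$ in either
collar algebra. Transporting the two factors and the normalized state along it
proves the lemma.
\end{proof}

Fix these data, and let $\eta\in\mathcal P$ represent $\omega$. Set
$M_0^-=JM_0^+J$ and $M_1^+=JM_1^-J$. For $s\in\Zbb/2$, set
\[
Q_s=\A([s\pi,(s+1)\pi]),\qquad X_s=[(s-1)\pi+\epsilon,(s+1)\pi-\epsilon].
\]
Thus $M_s^-$ lies just before the point $s\pi$, and $M_s^+$ just after it. For
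both values of $s$, the factors $M_s^+$ and $M_{s+1}^-$ are each other's
relative commutants in $Q_s$, and are invariant under the modular group of
$(Q_s,\eta)$. Let $E_s:Q_s\to M_{s+1}^-$ be the resulting expectation, and let
$e_s$ be its Jones projection. Since $e_s$ commutes with $J$,
\begin{equation}\label{eq:jones}
e_s\Hs=\overline{M_{s+1}^-\eta}=\overline{M_{s+1}^+\eta}.
\end{equation}

\begin{lm}\label{lm:base}
The following hold for each $s\in\Zbb/2$.
\begin{enumerate}[label=(\alph*)]
\item The projection $e_s$ commutes with $M_{s+1}^\pm$. Both $e_s$ and
$M_s^\pm$ lie in $\A(X_s)$.
\item We have $e_s(M_s^-\vee Q_s)e_s=M_{s+1}^-e_s$ and
$e_sM_s^-e_s=\Cbb e_s$.
\item The algebra $M_{s+1}^-$ is generated by its intersections with
$\A([s\pi,t])$ for $s\pi<t<(s+1)\pi$.
\item If $e_s\zeta=\zeta$, then $e_s|\zeta|=|\zeta|$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) The first claim follows from (S2). The algebras $M_s^\pm$ also commute with
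$M_{s+1}^-\vee M_{s+1}^+$, which contains $\A(X_s')$ by (N2). Now apply (N1).

(b) Let $\sigma$ be the modular group of $(Q_s,\eta)$. Let $m\in M_s^+$ be
entire for $\sigma$, and put $m'=\sigma_{-i/2}(m^*)\in M_s^+$. Then
$JmJ\eta=m'\eta$. For $a\in M_{s+1}^-$,
\[
JmJ\,a\eta=am'\eta=m'a\eta .
\]
Thus $JmJe_s=m'e_s$, and so $e_s\,xJmJ\,e_s=E_s(xm')e_s$ for $x\in Q_s$. The
products $xJmJ$ span a $\sigma$-weakly dense subalgebra of $M_s^-\vee Q_s$.
This proves the first identity. Next, $E_s$ maps $M_s^+$ into the center of
$M_{s+1}^-$. Hence $e_sM_s^+e_s=\Cbb e_s$, and conjugation by $J$ gives the
second identity.

(c) Let $(s+1)\pi-\epsilon\leq t<(s+1)\pi$ and $x\in\A([s\pi,t])$. Then $x$
commutes with the subalgebra $\A([t,(s+1)\pi])$ of $M_{s+1}^-$, and therefore so
does $E_s(x)$. By \eqref{eq:rel}, $E_s(x)\in\A([s\pi,t])$. The claim follows
from (N1) and the normality of $E_s$.

(d) By \eqref{eq:jones}, $e_s$ is the Jones projection of a subalgebra $M$ of
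$Q$, namely $M_1^-$ if $s=0$ and $M_0^+$ if $s=1$. Let $E:Q\to M$ be the
expectation. By (S2), the natural cone of $(M,\eta)$ is the closure of
$\{aJa\eta:a\in M\}$, so it lies in $e_s\Hs\cap\mathcal P$. Let $\xi$ be the
vector in this cone inducing the same functional on $M$ as $\zeta$. For
$x\in Q$,
\[
\langle\xi,x\xi\rangle=\langle\xi,E(x)\xi\rangle
=\langle\zeta,E(x)\zeta\rangle=\langle\zeta,x\zeta\rangle .
\]
Hence $\xi=|\zeta|$.
\end{proof}

\subsection{Lifting the projections to a covering}

Let $\varphi$ be a covering of degree $N\geq3$. List the points of
$\varphi^{-1}(\{0,\pi\})$ in cyclic order as $p_j$, $j\in\Zbb/2N$, with
$\varphi(p_j)=j\pi$. We call the intervals $[p_j,p_{j+1}]$ the \textbf{tiles}
of $\varphi$. Let $\iota_j$ be the inverse of $\varphi$ on $X_{j\bmod2}$ whose
image contains $p_j$. This image lies in the open arc $(p_{j-1},p_{j+1})$. Set
\[
\wt e_j=(\iota_j)_*(e_{j\bmod2}),\qquad
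\wt M_j^\pm=(\iota_j)_*(M_{j\bmod2}^\pm).
\]
For integers $j<b\leq j+2N-1$, set
\[
P_{j,b}=(\wt M_j^+)'\cap\A([p_j,p_b]).
\]

\begin{lm}\label{lm:lift}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item $P_{j,b}$ is a factor commuting with $\wt e_j$, and
\[
\wt e_j\big(\wt M_j^-\vee\A([p_j,p_b])\big)\wt e_j=P_{j,b}\,\wt e_j,\qquad
\wt e_j\wt M_j^-\wt e_j=\Cbb\wt e_j .
\]
\item $P_{j,j+1}=\wt M_{j+1}^-$. If $b\geq j+2$, then
$P_{j,b}=\wt M_{j+1}^-\vee\A([p_{j+1},p_b])$.
\item If $j<k<b$, then $\wt e_k\in P_{j,b}$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $s=j\bmod2$ and $u=(s+1)\pi$. The point $p_b$ is outside $\iota_j(X_s)$. So
$\iota_j$ extends to a diffeomorphism $\gamma$ of $S^1$ with $\gamma(u)=p_b$.
Then $\gamma_*$ sends
\[
e_s\mapsto\wt e_j,\qquad M_s^\pm\mapsto\wt M_j^\pm,\qquad
Q_s\mapsto\A([p_j,p_b]),\qquad M_{s+1}^-\mapsto P_{j,b}.
\]
Thus (a) follows from Lemma~\ref{lm:base}(a),(b).

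(b) Let $\iota:[s\pi,u]\to[p_j,p_{j+1}]$ be the inverse of $\varphi$. Then
$\iota_*$ sends $M_s^+$ to $\wt M_j^+$ and $M_{s+1}^-$ to $\wt M_{j+1}^-$. This
gives the first claim. Now let $b\geq j+2$, and let
$P=\wt M_{j+1}^-\vee\A([p_{j+1},p_b])$. Clearly $P\subset P_{j,b}$. By (N2),
$P$ contains $\A(K)$ for $K=[\iota(u-\epsilon),p_b]$.

Fix $t\in(u-\epsilon,u)$. The maps $\iota$ and $\gamma$ agree on
$[s\pi,u-\epsilon]$, and both send $t$ into the interior of $K$. Hence there is
a diffeomorphism $\chi$ supported in $K$ with $\chi\circ\iota=\gamma$ on
$[s\pi,t]$. For $m\in M_{s+1}^-\cap\A([s\pi,t])$ we obtain
\[
\gamma_*(m)=U(\chi)\iota_*(m)U(\chi)^{-1}\in P .
\]
By Lemma~\ref{lm:base}(c), $P_{j,b}=\gamma_*(M_{s+1}^-)\subset P$.

(c) We have $\wt e_k\in\A([p_j,p_b])$. If $k\geq j+2$, then $\wt e_k$ commutes
with $\wt M_j^+$ by (N1). For $k=j+1$, note that $e_{s+1}$ and $M_s^+$ commute
and lie in the algebra of the single interval $[s\pi,(s+2)\pi-\epsilon]$. Lift
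this interval to the one starting at $p_j$.
\end{proof}

The next proposition says that the lifted projections satisfy a condition of
local topological order, in the spirit of \cite{BHM10}.

\begin{pp}\label{pp:lto}
The projections $\wt e_j$ commute. For $a<b\leq a+2N-2$, the product
$\wt e_{a,b}=\wt e_a\wt e_{a+1}\cdots\wt e_b$ is nonzero, and
\begin{equation}\label{eq:lto}
\wt e_{a,b}\,\A([p_a,p_b])\,\wt e_{a,b}=\Cbb\,\wt e_{a,b}.
\end{equation}
In particular, all unit vectors in the range of $\wt e_{a,b}$ induce the same
state on $\A([p_a,p_b])$.
\end{pp}

\begin{proof}
Any two distinct indices can be written as $j,k$ with $j<k\leq j+N$. Then
$\wt e_k\in P_{j,k+1}$, which commutes with $\wt e_j$.

The map $y\mapsto\wt e_ay$ is a nonzero normal homomorphism on the factor
$P_{a,b+1}$, and hence is injective. This factor contains
$\wt e_{a+1}\cdots\wt e_b$. So $\wt e_{a,b}\neq0$ by induction on $b-a$.

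Let $x\in\A([p_a,p_b])$. By Lemma~\ref{lm:lift}(a), we have
$\wt e_ax\wt e_a=y_a\wt e_a$ with $y_a\in P_{a,b}$. By
Lemma~\ref{lm:lift}(a),(b), we find successively $y_j\in P_{j,b}$ for $a<j<b$
such that $\wt e_jy_{j-1}\wt e_j=y_j\wt e_j$. The operators
$x,y_a,\dots,y_{b-1}$ all have the same compression by $\wt e_{a,b}$. Finally
$y_{b-1}\in\wt M_b^-$, so its compression by $\wt e_b$ is scalar.
\end{proof}

\subsection{Comparison with the twisted vacuum}

Set
\[
\Pi_\varphi=\prod_{j\in\Zbb/2N}\wt e_j .
\]
In the twisted representation, this is the product of the actions of
$e_0^{\otimes N}$ and $e_1^{\otimes N}$.

\begin{thm}\label{thm:line}
Let $\varphi$ have odd degree $N\geq3$. Then $\Pi_\varphi$ has rank one,
$\Pi_\varphi\Omega_\varphi\neq0$, and
\begin{equation}\label{eq:eigen}
\boxed{~W_\varphi\Pi_\varphi=\vartheta_\varphi\Pi_\varphi~}
\end{equation}
\end{thm}

\begin{proof}
Deck transformations permute the $\wt e_j$, so $W_\varphi$ commutes with
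$\Pi_\varphi$. Thus \eqref{eq:eigen} follows from the first two claims and
Lemma~\ref{lm:spin}. To prove those claims, we conjugate by the unitary
defining $\Omega_\varphi$. So we may assume that $\varphi(\theta)=N\theta$,
$p_j=j\pi/N$, and $\Omega_\varphi=\Omega$. Then $Q=\A([p_0,p_N])$. Since
$\varphi$ commutes with $r$ and $Je_sJ=e_s$, we have $J\wt e_jJ=\wt e_{-j}$.

\textbf{Step 1.} We find a unit vector in $\mathcal P$ fixed by $\Pi_\varphi$.
By Prop.~\ref{pp:lto}, there is a unit vector $\zeta$ in the range of
$\wt e_{0,N}$. Put $\xi=|\zeta|$. If $0<j<N$, then $\wt e_j\in Q$, so
$\langle\xi,\wt e_j\xi\rangle=1$ and $\wt e_j\xi=\xi$. Since $J\xi=\xi$, we also
have $\wt e_{-j}\xi=\xi$.

It remains to treat $\wt e_0$ and $\wt e_N$. As $N$ is odd, these are the lifts
of $e_0$ and $e_1$ along
\[
\iota_0(\theta)=\theta/N,\qquad \iota_N(\pi+\theta)=\pi+\theta/N
\qquad(|\theta|\leq\pi-\epsilon).
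\]
Each of these maps extends to a diffeomorphism as in Lemma~\ref{lm:cone}. So
each of the two projections has the form $Ve_sV^*$, where $V$ commutes with the
operation $|\cdot|$. Since $e_s$ fixes $V^*\zeta$, Lemma~\ref{lm:base}(d) shows
that it fixes $|V^*\zeta|=V^*\xi$. Hence $\Pi_\varphi\xi=\xi$. By (S1),
$\langle\xi,\Omega\rangle\neq0$, and so $\Pi_\varphi\Omega\neq0$.

\textbf{Step 2.} Let $\xi'$ be any unit vector in the range of $\Pi_\varphi$.
By Prop.~\ref{pp:lto}, $\xi$ and $\xi'$ induce the same state on $Q$. By (S3),
$\xi'=v\xi$ for some $v\in Q'=\A([p_N,p_{2N}])$. Applying \eqref{eq:lto} to
$[p_N,p_{2N}]$ gives $\xi'=\Pi_\varphi v\Pi_\varphi\xi\in\Cbb\xi$.
\end{proof}

\section{Relating coverings of different degrees; Main Theorem}

\begin{thm}[Main Theorem]\label{thm:main}
If a net with anomaly $c$ has a cut, then $c=0$.
\end{thm}

\begin{proof}
\textbf{Step 1.} We construct four coverings. Fix an odd $N\geq11$. Let
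$\varphi_\emptyset(\theta)=N\theta$, and keep the notation $p_j=j\pi/N$ and
$\wt e_j$ for this covering. For $0\leq m\leq4$, set
\[
Y_1(m)=[p_{-m},p_{1+m}],\qquad Y_2(m)=[p_{N-m},p_{N+1+m}].
\]
The intervals $Y_1(4)$ and $Y_2(4)$ are disjoint. For $i=1,2$, choose a smooth
$h_i\geq0$ supported in the interior of the tile $Y_i(0)$, with
$\int h_i=4\pi$. For $S\subset\{1,2\}$, define $\varphi_S$ by
\[
\varphi_S(0)=0,\qquad \varphi_S'=N+\sum_{i\in S}h_i .
\]
This is a covering of odd degree $N+2|S|$. It agrees with $\varphi_\emptyset$
outside the tiles $Y_i(0)$, $i\in S$. Write $f_S,W_S,\vartheta_S,\Pi_S$ for the
associated objects, and abbreviate the subscripts to $\emptyset,1,2,12$. Then
\begin{equation}\label{eq:fields}
f_S=\frac1N+\sum_{i\in S}g_i,\qquad g_i=\frac1{N+h_i}-\frac1N ,
\end{equation}
where $g_i$ is supported in $Y_i(0)$.

\textbf{Step 2.} We relate the four lines. Let $\xi$, $\xi_1$, $\xi_2$ be unit
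vectors spanning the ranges of $\Pi_\emptyset$, $\Pi_1$, $\Pi_2$. The
projections $\wt e_2,\dots,\wt e_{2N-1}$ are among the lifted projections of
both $\varphi_\emptyset$ and $\varphi_1$. By Prop.~\ref{pp:lto}, $\xi$ and
$\xi_1$ induce the same state on $\A([p_2,p_{2N-1}])=\A(Y_1(1))'$. Likewise,
$\xi$ and $\xi_2$ induce the same state on $\A(Y_2(1))'$. By (S3), there are
\[
v_i\in\A(Y_i(1))\quad\text{with}\quad v_i\xi=\xi_i,\quad v_i^*v_i\xi=\xi .
\]
The vector $\xi_{12}=v_1v_2\xi=v_2\xi_1=v_1\xi_2$ is nonzero, since
$v_1^*\xi_{12}=\xi_2$.

Each lifted projection $e$ of $\varphi_{12}$ is localized in the union of two
adjacent tiles of $\varphi_\emptyset$. This union misses at least one of
$Y_1(1)$ and $Y_2(1)$. If it misses $Y_2(1)$, then $e$ is a lifted projection
of $\varphi_1$ and commutes with $v_2$, so it fixes $v_2\xi_1$. The other case
is symmetric. Therefore $\Pi_{12}\xi_{12}=\xi_{12}$.

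\textbf{Step 3.} We show that there are $w_i\in\A(Y_i(2))$ with
\begin{equation}\label{eq:cocycle}
W_1=W_\emptyset w_1,\qquad W_2=W_\emptyset w_2,\qquad
W_{12}=W_\emptyset w_1w_2 .
\end{equation}
For $n\geq1$, put $a=e^{2\pi iT(f_\emptyset)/n}$ and
$b_k=e^{2\pi iT(g_k)/n}$ for $k=1,2$. The groups generated by $T(g_1)$ and
$T(g_2)$ lie in the commuting algebras $\A(Y_1(0))$ and $\A(Y_2(0))$. By (N4)
and the Trotter product formula, $b_1b_2=e^{2\pi iT(g_1+g_2)/n}$. A second
application of this formula gives the strong limits
\[
W_S=\lim_{n\to\infty}\Big(a\prod_{i\in S}b_i\Big)^n .
\]
Set
\[
w_{i,n}=(a^{-(n-1)}b_ia^{n-1})\cdots(a^{-1}b_ia)\,b_i .
\]
For $0\leq k\leq n$, the unitary $a^k$ implements a rotation by at most two
tiles. Hence $w_{i,n}\in\A(Y_i(2))$. Since these two algebras commute,
\[
\Big(a\prod_{i\in S}b_i\Big)^n=W_\emptyset\prod_{i\in S}w_{i,n}.
\]
Taking $S=\{i\}$ shows that $w_{i,n}$ converges strongly to some
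$w_i\in\A(Y_i(2))$. As the $w_{i,n}$ are unitary, we may pass to the limit in
the product. This proves \eqref{eq:cocycle}.

\textbf{Step 4.} We compare the eigenvalues. Put
$x_i=W_\emptyset w_iv_iW_\emptyset^{-1}\in\A(Y_i(4))$. By \eqref{eq:eigen} and
\eqref{eq:cocycle},
\[
\vartheta_\emptyset x_i\xi=W_iv_i\xi=\vartheta_iv_i\xi .
\]
The operators $v_1,w_1,x_1$ commute with $v_2,w_2,x_2$. Therefore
\[
\vartheta_{12}\xi_{12}=W_\emptyset w_1v_1w_2v_2\xi
=\vartheta_\emptyset x_1x_2\xi
=\vartheta_2v_2x_1\xi
=\frac{\vartheta_1\vartheta_2}{\vartheta_\emptyset}\,\xi_{12}.
\]
So $\vartheta_\emptyset\vartheta_{12}=\vartheta_1\vartheta_2$. By
\eqref{eq:fields}, the integrals in \eqref{eq:spin} cancel from this identity,
because $g_1$ and $g_2$ have disjoint supports. What remains is
\[
\frac c{24}\Big(\frac1N-\frac2{N+2}+\frac1{N+4}\Big)
=\frac c{3N(N+2)(N+4)}\in\Zbb .
\]
This holds for all odd $N\geq11$. Hence $c=0$.
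\end{proof}

The theorem can be restated as a property of modular flows. It may be compared
with the proposal of \cite{KSKA22} to extract the chiral central charge from
commutators of modular Hamiltonians.

\begin{co}
Let $\A$ have anomaly $c\neq0$, and let $I_-,I_+$ be collars at opposite ends
of an interval $I$. For every faithful normal state $\omega$ on $\A(I)$, there
is $t\in\Rbb$ such that $\sigma_t^\omega(\A(I_-))$ does not commute with
$\A(I_+)$.
\end{co}

\begin{proof}
Otherwise $\bigvee_t\sigma_t^\omega(\A(I_-))$ is a cut, by Takesaki's theorem.
\end{proof}

\section{Applications}

\subsection{Finite interfaces}

\begin{lm}\label{lm:rep}
Let $\C$ be a net, and let an interval $I$ be divided into three consecutive
intervals $I_-,I_0,I_+$. Let $\C(I)$ act normally on a nonzero Hilbert space
$\Ks$. Suppose that the commutant of $\C(I_0)$ in $B(\Ks)$ has a faithful
normal conditional expectation onto a subalgebra that contains $\C(I_-)$ and
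commutes with $\C(I_+)$. Then $\C$ has a cut.
\end{lm}

\begin{proof}
By (S4), we may identify $\Ks$ with the vacuum Hilbert space as a
$\C(I)$-module. The commutant of $\C(I_0)$ is then $\C(I_0')$, and $I_\pm$ are
collars at opposite ends of $I_0'$.
\end{proof}

Divide the circle into four consecutive intervals $K_1,K_2,K_3,K_4$. Let
$\widehat K_1,\widehat K_3$ be disjoint intervals containing $K_1,K_3$ in their
interiors. In the next definition and theorem, $\B$ may also be the trivial net
$\Cbb$, whose anomaly is $0$.

\begin{df}\label{df:interface}
A \textbf{finite interface} between nets $\A$ and $\B$ consists of a normal
action of $\A(\widehat K_1)\vt\B(\widehat K_3)$ on a nonzero Hilbert space
$\Ks$, and commuting von Neumann algebras $D_2,D_4$ on $\Ks$, such that:
\begin{enumerate}[label=(\arabic*)]
\item $D_k$ contains $\A(\widehat K_1\cap K_k)$ and $\B(\widehat K_3\cap K_k)$
for $k=2,4$;
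\item multiplication extends to an isomorphism $D_2\vt D_4\to D_2\vee D_4$;
\item $D_2\vee D_4$ is contained in $(\A(K_1)\vee\B(K_3))'$, with a faithful
normal conditional expectation.
\end{enumerate}
\end{df}

\begin{rem}\label{rem:interface}
The definition is modeled on the vacuum sector of a finite defect
\cite{BDH19,BDH22}, with $D_2,D_4$ the algebras around the two defect points.
Condition (3) holds in particular for inclusions of finite index. For example,
a completely rational net $\B$ has a finite interface with itself: take its
vacuum representation and $D_k=\B(K_k)$. Then (3) follows from the finiteness
of the $\mu$-index \cite{KLM01}.

Condition (2) cannot be dropped. For $\B=\Cbb$ and any $\A$, the algebras of the
two halves of $K_1'$ in the vacuum representation satisfy (1) and (3), provided
that the dividing point lies in $K_3$.
\end{rem}

\begin{thm}\label{thm:interface}
If there is a finite interface between $\A$ and $\B$, then
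$\A\otimes\overline\B$ has a cut. Hence $\A$ and $\B$ have the same anomaly.
\end{thm}

\begin{proof}
By (N3), we may assume that $K_3=rK_1$ and $\widehat K_3=r\widehat K_1$. Then
$r$ preserves $K_2$ and $K_4$. For $\C=\A\otimes\overline\B$, we have
$\C(\widehat K_1)=\A(\widehat K_1)\vt\B(\widehat K_3)$, and $D_k$ contains
$\C(\widehat K_1\cap K_k)$. Compose the expectation in (3) with the slice map
$D_2\vt D_4\to D_2$ given by a faithful normal state on $D_4$. Then
Lemma~\ref{lm:rep} applies with $I=\widehat K_1$ and $I_0=K_1$. The last claim
follows from Thm.~\ref{thm:main} and Example~\ref{eg:nets}.
\end{proof}

\subsection{The free fermions are not periodic}

We first spell out what is used from the definitions in
\cite{DH11,BDH18,BDH19}. Suppose that a $\Zbb/2$-graded net $\F$ is Morita
equivalent to the trivial net. Then there are an $\F$-$\Cbb$ defect $D$, a
$\Cbb$-$\F$ defect $E$, and an invertible sector $\Ks$ between their fusion and
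the identity defect of $\F$.

Fusion over the trivial net is the graded spatial tensor product. So the fused
defect assigns to a half-circle an algebra $N_-\widehat\otimes N_+$, where
$N_-$ comes from $D$ and $N_+$ from $E$. The identity defect assigns the
algebra $\F(I_0)$ to the opposite half-circle $I_0$. By the definition of a
sector, the action of $\F(I_0)$ on $\Ks$ extends to a slightly larger interval
$I$, compatibly with the action of the fused defect on the overlaps. Sectors
are composed by Connes fusion over the half-circle algebras, so an invertible
sector is an invertible bimodule for these algebras. Thus we obtain:

\begin{enumerate}
\item[$(*)$] There are an interval $I$ divided into consecutive intervals
$I_-,I_0,I_+$, and a normal graded action of $\F(I)$ on a nonzero graded
Hilbert space $\Ks$, such that the graded commutant of $\F(I_0)$ is a graded
spatial tensor product $N_-\widehat\otimes N_+$ with $\F(I_\pm)\subset N_\pm$.
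\end{enumerate}

\begin{thm}\label{thm:fermion}
Let $\F$ be either $\Fer(n)$ with $n\geq1$, or a trivially graded net with
nonzero anomaly. Then $(*)$ fails. In particular, there is no invertible defect
between $\F$ and the trivial net.
\end{thm}

\begin{proof}
Let $\A$ be the even subnet of $\F$. If $\F=\Fer(n)$, then $\A$ is a conformal
net with central charge $n/2$. It is a finite-index extension of
$\mathrm{Vir}_{1/2}^{\otimes n}$, and hence is completely rational
\cite{KL04,Lon03}. So in both cases $\A$ is a net with nonzero anomaly.

Assume $(*)$, and take all commutants in $B(\Ks)$. There is a faithful normal
conditional expectation $\A(I_0)'\to\F(I_0)'$. In the trivially graded case it
is the identity. For $\Fer(n)$ it is $x\mapsto\frac12(x+uxu)$, where
$u\in\F(I_0)$ is an odd self-adjoint unitary, such as a normalized real smeared
fermion field.

Let $\Gamma$ be the grading operator of $\Ks$, and let $Z=(1+i\Gamma)/(1+i)$ be
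the Klein transformation. Then
\[
\F(I_0)'=Z(N_-\widehat\otimes N_+)Z^* .
\]
Slicing by an even faithful normal state on $N_+$ gives a faithful normal
conditional expectation from this algebra onto $M=ZN_-Z^*$. Since $Z$ commutes
with even operators, $M$ contains $\A(I_-)$ and commutes with $\A(I_+)$. By
Lemma~\ref{lm:rep}, $\A$ has a cut. This contradicts Thm.~\ref{thm:main}.
\end{proof}

The free fermion nets are invertible under the tensor product \cite{DH11}.
Hence the nets $\Fer(n)$, $n\geq0$, are pairwise Morita inequivalent.

\subsection{Isomorphisms with bounded spread}

Identify $\Rbb$ with the complement of a point in $S^1$ by an
orientation-preserving diffeomorphism. For a net $\A$, set
$\A_{\mathrm{loc}}=\bigcup_n\A([-n,n])$. Given nonzero Hilbert spaces $\Ks_j$,
$j\in\Zbb$, the associated \textbf{spin chain} is the family
\[
\Ss([a,b])=\overline{\bigotimes}_{j\in\Zbb\cap[a,b]}B(\Ks_j).
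\]
Let $\B$ be a net or a spin chain. A $*$-isomorphism
$\alpha:\A_{\mathrm{loc}}\to\B_{\mathrm{loc}}$ has \textbf{bounded spread} if
there is an integer $d\geq1$ such that $\alpha$ maps each $\A([a,b])$ normally
into $\B([a-d,b+d])$, and $\alpha^{-1}$ has the analogous property.

\begin{lm}\label{lm:transfer}
Suppose that two nets $\C_1,\C_2$ are isomorphic with bounded spread. If $\C_2$
has a cut, then so does $\C_1$.
\end{lm}

\begin{proof}
Identify the two unions of local algebras. Put $l=d+2$ and $L=l+3d$. By (N3),
there is a faithful normal conditional expectation $E:\C_2([-L,L])\to M$, where
$M$ contains $\C_2([-L,-1])$ and commutes with $\C_2([1,L])$.

Let $x\in\C_1([-l,l])$. Since $x$ commutes with $\C_2([-L,-l-d])\subset M$, so
does $E(x)$. By \eqref{eq:rel},
\[
E(x)\in\C_2([-l-d,1])\subset\C_1([-l-2d,l]).
\]
Similarly, $E(x)$ commutes with $\C_1([-l-2d,-l])$, because this algebra lies in
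$M$ and commutes with $x$. So $E(x)\in\C_1([-l,l])$, again by \eqref{eq:rel}.
Thus $E$ restricts to an expectation of $\C_1([-l,l])$ onto its intersection
with $M$. This intersection contains $\C_1([-l,-d-1])$ and commutes with
$\C_1([d+1,l])$.
\end{proof}

\begin{thm}\label{thm:spread}
Let $\A$ be a net with anomaly $c$.
\begin{enumerate}
\item If $\A$ is isomorphic with bounded spread to a spin chain $\Ss$, then
$c=0$.
\item If $\A$ is isomorphic with bounded spread to a nontrivial completely
rational conformal net $\B$, then $c$ is the central charge of $\B$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Identify $\A_{\mathrm{loc}}$ with $\Ss_{\mathrm{loc}}$. Put $l=3d+1$ and
$I=[-l,l]$, and set
\[
M_-=\A(I)\cap\Ss([-l-d,0]),\qquad M_+=\A(I)\cap\Ss([1,l+d]).
\]
Then $\A([-l,-d])\subset M_-$ and $\A([d+1,l])\subset M_+$. Moreover,
\[
\A([-d,d+1])\subset\Ss([-2d,0])\vee\Ss([1,2d+1])\subset M_-\vee M_+ .
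\]
By (N2), $\A(I)=M_-\vee M_+=M_-\vt M_+$. Hence $M_-$ is a cut, and $c=0$ by
Thm.~\ref{thm:main}.

(2) By Rem.~\ref{rem:interface} and Thm.~\ref{thm:interface},
$\B\otimes\overline\B$ has a cut. Tensoring the given isomorphism with the
identity of $\overline\B$ preserves bounded spread. So
$\A\otimes\overline\B$ has a cut by Lemma~\ref{lm:transfer}, and its anomaly
vanishes by Thm.~\ref{thm:main}.
\end{proof}

\end{document}
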